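\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\def\E{\mathbb E}\def\bP{\mathbb P}\def\R{\mathbb R}\def\X{\mathbb X}\def\bS{\mathbb S}
\def\cL{\mathcal L}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cK{\mathcal K}
\def\e{\varepsilon}\def\pa{\partial}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}
\title{\bf An Evans--Krylov Theorem in Infinite Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that concave, fully nonlinear parabolic equations on a Hilbert space have unique classical solutions on arbitrary time intervals, with Hessians that are H\"older continuous along the directions of the noise. The diffusion coefficients must be uniformly nondegenerate and lie within a bounded Hilbert--Schmidt distance of a reference covariance. No smallness is needed, and the theorem fails for every weaker Schatten norm. The proof treats the Hessian as a backward component of a forward-backward SDE. It gives a dimension-free $C^{2,\alpha}$ estimate without the Krylov--Safonov theory. Higher derivatives follow by a bootstrap. The results apply to stochastic heat equations with space-time white noise and controlled volatility.
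\end{abstract}

\noindent{\bf Keywords.} Evans--Krylov theorem, HJB equations in Hilbert spaces, forward-backward SDEs, volatility control

\medskip
\noindent{\it 2020 AMS Mathematics subject classification:} 35R15, 35K55, 35B65, 60H30, 93E20

\section{Introduction}

When the volatility of a diffusion is controlled, the dynamic programming equation is fully nonlinear, and the optimal control depends on the Hessian of the value function. In finite dimensions this Hessian is provided by the theorem of Evans \cite{Evans} and Krylov \cite{Krylov}: solutions of concave, uniformly elliptic or parabolic equations have H\"older continuous second derivatives. Safonov \cite{Safonov} and Caffarelli \cite{Caf} extended it to H\"older coefficients. The standard proofs rest on the Krylov--Safonov theory, and their constants depend on the dimension. See Caffarelli-Silvestre \cite{CS} for a short account and Kim-Lee \cite{KL} for recent quantitative bounds.

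The control of stochastic PDEs leads to the same equations on a Hilbert space. Viscosity solutions were developed there by Lions \cite{Lions} and \'Swi\k{e}ch \cite{Swiech}, among others; see the monograph of Fabbri-Gozzi-\'Swi\k{e}ch \cite{FGS}. Regular solutions are known for linear equations, see Gross \cite{Gross}, Piech \cite{Piech}, Cannarsa-Da Prato \cite{CD2} and Athreya-Bass-Gordina-Perkins \cite{ABGP}. They are also known for semilinear equations, where only the drift is controlled, see Cannarsa-Da Prato \cite{CD1}, Gozzi \cite{Gozzi} and Fuhrman-Tessitore \cite{FT}.

For controlled volatility, the general regularity results we know of stop at semiconcavity and bounds of $C^{1,1}$ type, see \cite{Lions} and de Feo-\'Swi\k{e}ch-Wessels \cite{dFSW}. These need regular data and do not give a continuous Hessian. To our knowledge it has remained open whether the Evans--Krylov theorem has an infinite-dimensional counterpart. This paper provides one. We study
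\begin{equation}\label{HJB}
\pa_tu+\tfrac12\tr D^2u+Ax\cdot Du+G(t,x,u,Du,D^2u)=0,\qquad u(T,\cdot)=g,
\end{equation}
where $D$ is the derivative along the directions of the noise and $A\le0$ is a diagonal, possibly unbounded operator. The main example is
\[
G=\inf_\nu\Big\{\tfrac12\big(a(x,\nu)-I\big):D^2u+b(x,\nu)\cdot Du+f(x,\nu)\Big\},\qquad a\ge\lambda I,\quad |a-I|\le K,
\]
with $|\cdot|$ the Hilbert--Schmidt norm and $K$ arbitrary. By the Feldman--H\'ajek theorem, the bound on $a-I$ is a quantitative way of saying that the Gaussian laws with covariances $a$ and $I$ are equivalent. For H\"older coefficients and bounded, uniformly continuous $g$, Theorem \ref{thm-main} gives a unique classical solution. With $\rho=\min(1,T-t)$, it satisfies
\begin{equation}\label{EK}
\rho\,|D^2u(t,x)|+\rho^{1+\alpha/2}\,\frac{|D^2u(t,x+k)-D^2u(t,x)|}{|k|^\alpha}\le C\big(1+\sup|g|\big).
\end{equation}

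Our starting point is an idea of Mou-Zhang-Zhou \cite{MZZ}. For mean field games with volatility control, they adjoin the gradient and the Hessian of the value function to the backward variables. This yields a forward-backward SDE whose volatility depends on $Y$ and not on $Z$, and they bootstrap by differentiating it. Their results concern short horizons, smooth data and a fixed state dimension. We use the same enlarged system to obtain a priori estimates on arbitrary horizons.

The argument is easiest to describe for $A=0$ and $G=G(D^2u)$. Concavity makes the Hessian component a matrix submartingale, and ellipticity bounds its energy. So the Hessian is almost constant along the forward process on most time scales. On such a scale the gradient is almost affine along this process. Since the gradient is Lipschitz, a coupling transfers this property to the uncontrolled Gaussian process. Gaussian integration by parts then shows that the Hessian is close to that of a solution of the linear equation. No covering or volume argument is needed.

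Several other ingredients are borrowed. The use of concavity and ellipticity against each other goes back to \cite{Evans,Krylov}, and freezing the coefficients to \cite{Safonov,Caf}. The coupling is of the type used by Hairer-Mattingly-Scheutzow \cite{HMS} and Kulik-Scheutzow \cite{KS}. The product functions in the bootstrap are those of Bernstein's method, in the form used by Shi \cite{Shi}.

The paper makes three contributions. The first is the estimate \eqref{EK}, with constants independent of the dimension and of any smoothness of $G$ beyond the Lipschitz and H\"older bounds. The second is the resulting well-posedness theory, including smooth solutions and optimal feedback controls when $G$ is smooth. The third is a counterexample: if $a-I$ is only bounded in every Schatten norm of order $p>2$, the value function need not even be $C^{1,\alpha}$ along a line. We do not treat general generators, since $A$ and the reference covariance must be simultaneously diagonal. When $A\ne0$ we also need a compatibility condition between $A$ and the second-order part of $G$.

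Section \ref{sect-pre} contains the setting and some standard tools. Section \ref{sect-model} proves the key decay estimate, and Section \ref{sect-general} extends it to general $G$. Section \ref{sect-infinite} passes to infinite dimensions, and Section \ref{sect-boot} carries out the bootstrap. Sections \ref{sect-control} and \ref{sect-sharp} contain the application to control and the counterexample. A technical proof is postponed to Section \ref{sect-app}.

\medskip
\noindent{\bf Notation.}
\begin{itemize}
\item For a vector, matrix or tensor, $|\cdot|$ is the square root of the sum of the squared entries. The inner product of matrices is written with a colon.
\item $\|\cdot\|$ is the supremum of $|\cdot|$ over the domain at hand, and $\|\cdot\|_p$ is the norm of $L^p(\bP)$.
\item $Ju:=(u,Du,D^2u)$ and $u(t):=u(t,\cdot)$.
\item Except in Section \ref{sect-app}, the constants $C$ and those implicit in $O(\cdot)$ never depend on the dimension.
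\end{itemize}

\section{Preliminaries}\label{sect-pre}

Fix $T>0$ and sequences $q_i>0$, $\mu_i\ge0$. The state space is the Hilbert space
\[
\X:=\Big\{x\in\R^{\mathbb N}:\ |x|_\X^2:=\sum_iq_ix_i^2<\infty\Big\}.
\]
Let $A:=\mathrm{diag}(-\mu_i)$ and $S_h:=e^{hA}$. Let $\pi_d$ be the projection on the first $d$ coordinates, and $\Pi_\Lambda$ the projection on the coordinates with $\mu_i\le\Lambda$. Given a sequence $W$ of independent Brownian motions, set
\[
\xi^{t,x}_s:=S_{s-t}x+\int_t^sS_{s-\tau}\,dW_\tau,\qquad P_h\phi(x):=\E\,\phi(\xi^{0,x}_h).
\]
This is the general equation $d\xi=A\xi\,ds+Q^{1/2}dW$ with $A\le0$ and $Q>0$ simultaneously diagonal, written in coordinates that normalize the noise.

We denote by $D^ju(t,x)$ the Fr\'echet derivatives at $0$ of the map $\ell^2\ni k\mapsto u(t,x+k)$. Let $\bS$ be the space of symmetric Hilbert--Schmidt operators on $\ell^2$. The function $G$ depends on $t\in[0,T]$, $x\in\X$ and $y=(y_0,p,\gamma)\in\R\times\ell^2\times\bS$. Its second-order part is
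\[
G^\circ(t,x,y):=G(t,x,y_0,p,\gamma)-G(t,x,y_0,p,0).
\]

\begin{assum}\label{A}
There are $K\ge1$ and $\lambda,\delta\in(0,1]$ such that the following hold for all values of the variables and all $h\in(0,1]$.

\noindent(i) $q_i\le K$ and $\sum_iq_i\int_0^he^{-2\mu_is}ds\le Kh^\delta$.

\noindent(ii) $|G(t,x,0)|\le K$, $|G(t,x,y)-G(t,x,y')|\le K|y-y'|$, and
\[
|G(t,x,y)-G(t',x',y)|\le K(1+|y|)\big(|t-t'|+|x-x'|_\X\big)^\delta .
\]
(iii) $G$ is concave in $\gamma$, and for all $\eta\ge0$ of finite rank,
\[
G(t,x,y_0,p,\gamma+\eta)-G(t,x,y_0,p,\gamma)\ge-\tfrac{1-\lambda}2\tr\eta .
\]
(iv) $|G^\circ(t,S_hx,y)-G^\circ(t,x,y)|+|G(t,x,y_0,p,\Pi_{1/h}\gamma\Pi_{1/h})-G(t,x,y)|\le K(1+|y|)h^\delta$.
\end{assum}

If $A=0$, then (i) says that $Q$ has finite trace, and (iv) is empty. Even for linear equations, the first three terms of \eqref{HJB} need not exist separately. As usual since \cite{Gross}, their sum is interpreted through the semigroup.

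\begin{defn}\label{defn}
A classical solution of \eqref{HJB} is a bounded continuous function $u$ on $[0,T]\times\X$ with $u(T)=g$, such that for every $s<T$ the map $Ju:[0,s]\times\X\to\R\times\ell^2\times\bS$ exists, is bounded and continuous, and
\begin{equation}\label{duhamel}
u(t)=P_{s-t}u(s)+\int_t^sP_{\tau-t}\big[G(\tau,\cdot,Ju(\tau))\big]d\tau,\qquad 0\le t\le s.
\end{equation}
\end{defn}

In particular, $\cL_0u(t,x):=\lim_{h\downarrow0}h^{-1}[P_hu(t+h)(x)-u(t,x)]$ exists and equals $-G(t,x,Ju(t,x))$ at every point of $[0,T)\times\X$.

\medskip
Until the end of Section \ref{sect-general} we work in $\R^d=\pi_d\X$, where $\cL_0=\pa_t+\frac12\Delta+Ax\cdot D$. A function of $(t,x)$ is called \emph{regular} if it is smooth and bounded and each of its spatial derivatives is bounded. A regular function $U$ with $\cL_0U=0$ is called \emph{free}. It satisfies $U(t)=P_{s-t}U(s)$.

For smooth tensor-valued $\phi$ with bounded derivatives we have
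\begin{equation}\label{smooth}
D^jP_h\phi=S_h^{\otimes j}P_hD^j\phi,\qquad |D^jP_h\phi|^2\le(j/h)^jP_h|\phi|^2 .
\end{equation}
The identity is clear. For the inequality, note that $\pa_iP_h\phi(x)=h^{-1}\E[\phi(\xi_h^{0,x})\int_0^he^{-\mu_i\tau}dW^i_\tau]$. These stochastic integrals are orthogonal and have variance at most $h$, so Bessel's inequality gives the case $j=1$. The general case follows from $P_h=(P_{h/j})^j$.

A process is called \emph{admissible} from $(t,x)$ if
\begin{equation}\label{adm}
X_s=\xi_s^{t,x}+\int_t^sS_{s-\tau}\big(b_\tau d\tau+(\sigma_\tau-I)dW_\tau\big),
\end{equation}
where $b,\sigma$ are progressively measurable and $|b|+|\sigma-I|\le3K$. For $s-t\le1$,
\begin{equation}\label{close}
\|X_s-\xi^{t,x}_s\|_4\le C\sqrt{s-t},\qquad \|\phi(X_s)-P_{s-t}\phi(x)\|_2\le C\sqrt{s-t}\,\|D\phi\| ,
\end{equation}
with $C$ depending only on $K$. The first bound is the Burkholder--Davis--Gundy (BDG) inequality. The second follows from the first and the Gaussian Poincar\'e inequality.

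We call $G$ \emph{smooth} if it is $C^\infty$ and if $G$ and each of its derivatives are bounded when $y$ is bounded. Let $G$ be smooth, with
\begin{equation}\label{ell}
|\pa_yG|\le K,\qquad I+2\pa_\gamma G\ge\lambda I,
\end{equation}
and write $\cE\phi:=\cL_0\phi+G(\cdot,J\phi)$. Let $\phi,\psi\in C^{1,2}$ have bounded $J\phi,J\psi,\cE\phi,\cE\psi$. Define continuous functions $c,b,a$ by
\[
\big(c,b,\tfrac12(a-I)\big):=\int_0^1\pa_yG\big(\cdot,rJ\phi+(1-r)J\psi\big)dr .
\]
A weak solution of $dX=(AX+b)d\tau+a^{1/2}dW$, $X_t=x$, is admissible, because $|a^{1/2}-I|\le|a-I|$. It\^o's formula gives
\begin{equation}\label{FK}
(\phi-\psi)(t,x)=\E\Big[e^{\int_t^sc}(\phi-\psi)(s,X_s)-\int_t^se^{\int_t^\tau c}(\cE\phi-\cE\psi)(\tau,X_\tau)d\tau\Big].
\end{equation}

We also need a standard local existence result, proved in Section \ref{sect-app}.

\begin{lem}\label{lem-local}
Fix $d$, $\alpha\in(0,1)$ and a smooth $G$ satisfying \eqref{ell}. For $\phi\in C_b^\infty(\R^d)$ and $t_1\in(0,T]$, the problem $\cE u=0$, $u(t_1)=\phi$ has a regular solution on $[(t_1-\tau)^+,t_1]$. Here $\tau>0$ depends on $(t_1,\phi)$ only through an upper bound for $\|\phi\|_{C^{2+\alpha}}$.
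\end{lem}

\section{Decay estimates through the enlarged FBSDE}\label{sect-model}

In this section we study the model equation
\begin{equation}\label{model}
\cL_0v+G(D^2v)=0
\end{equation}
on a time interval of length at most one. We assume that $G$ is smooth and concave and that, for some $\Lambda\ge0$,
\begin{equation}\label{modelA}
a:=I+2DG\ge\lambda I,\qquad |DG|\le K,\qquad |A\,DG|\le K\Lambda .
\end{equation}
All constants in this section depend only on $K$ and $\lambda$.

Let $v$ be a regular solution, and set $\sigma:=a^{1/2}$, $w:=D^2v$ and $m:=\Lambda\|w\|$. By concavity,
\[
R:=-\big(D^2G(w)[\pa_iw,\pa_jw]\big)_{i,j}\ge0,\qquad\text{hence}\quad|R|\le\tr R .
\]
Given $(t,x)$, let $X$ solve $dX=AX\,d\tau+\sigma(w(\tau,X))dW$, $X_t=x$. Its coefficients are Lipschitz, and $X$ is admissible. Following \cite[Section 7]{MZZ}, put $Y^1_\tau:=Dv(\tau,X_\tau)$ and $Y^2_\tau:=w(\tau,X_\tau)$. Differentiating \eqref{model} twice and applying It\^o's formula, we obtain
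\begin{equation}\label{FBSDE}
\left\{\begin{aligned}
dX&=AX\,d\tau+\sigma(Y^2)\,dW,\\
dY^1&=-AY^1d\tau+Y^2\sigma(Y^2)\,dW,\\
dY^2&=\big(R-AY^2-Y^2A\big)d\tau+Z\,dW.
\end{aligned}\right.
\end{equation}
Here $Z=Dw\,\sigma(w)$ and $R$ are evaluated along $X$. The first consequence is a maximum principle for the whole Hessian.

\begin{lem}\label{lem-max}
For every $s\ge t$ and every function $U$ that is free on $[t,s]$,
\[
|D^2(v-U)(t,x)|+\E\int_t^s\tr R\,d\tau\le C\Big(\E|D^2(v-U)(s,X_s)|+\sqrt{s-t}\,\|D^3U(s)\|+m(s-t)\Big).
\]
\end{lem}

\begin{proof}
Put $\bar Y:=\E Y^2_s$ and $B:=\E\int_t^sR\,d\tau\ge0$. By \eqref{modelA}, for every symmetric matrix $\eta$,
\begin{equation}\label{Aeta}
|DG:(A\eta+\eta A)|\le2K\Lambda|\eta| .
\end{equation}
The drift of $G(Y^2)$ is
\[
DG:(R-AY^2-Y^2A)-\tfrac12a:R=-\tfrac12\tr R-DG:(AY^2+Y^2A).
\]
Therefore
\[
\tfrac12\tr B\le G(Y^2_t)-\E G(Y^2_s)+2Km(s-t).
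\]
Next, \eqref{FBSDE} gives $Y^2_t=\bar Y-B+A\eta+\eta A$ with $\eta=\E\int_t^sY^2d\tau$. By \eqref{Aeta} and $DG\ge-\frac{1-\lambda}2I$,
\[
G(Y^2_t)\le G(\bar Y)+\tfrac{1-\lambda}2\tr B+2Km(s-t).
\]
Combining the last two inequalities,
\begin{equation}\label{trB}
\tfrac\lambda2\tr B\le K\,\E|Y^2_s-\bar Y|+4Km(s-t).
\end{equation}
Let $\gamma:=P_{s-t}[D^2U(s)](x)$. By \eqref{close}, $\E|Y^2_s-\gamma|$ is bounded by the right side of the asserted inequality. Since $\E|Y^2_s-\bar Y|\le2\E|Y^2_s-\gamma|$, \eqref{trB} gives the bound for $\tr B$. The remaining bound follows from
\[
D^2(v-U)(t,x)=S_{s-t}(\bar Y-\gamma)S_{s-t}-\E\int_t^sS_{\tau-t}RS_{\tau-t}\,d\tau .\qedhere
\]
\end{proof}

We measure the oscillation of a Hessian by its distance from the Hessians of free functions:
\[
\omega(v;t,h):=\inf\Big\{\|D^2(v-U)\|+\sqrt h\,\|D^3U\|:\ U\text{ free on }[t,t+h]\Big\}.
\]
The norms are taken over $[t,t+h]\times\R^d$. The function $\omega$ is nondecreasing in $h$, and
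\begin{equation}\label{osc}
\omega(v;t,h)\le\|w\|,\qquad |w(t,x+k)-w(t,x)|\le2\,\omega(v;t,|k|^2).
\end{equation}
The next theorem is the key estimate of the paper.

\begin{thm}\label{thm-decay}
There is $\theta\in(0,\frac14]$, depending only on $K$ and $\lambda$, such that every regular solution of \eqref{model} on $[t_0,t_0+h]$ satisfies
\[
\omega(v;t_0,\theta h)\le\tfrac12\big(\omega(v;t_0,h)+mh\big).
\]
\end{thm}

\begin{proof}
Take $M>\omega(v;t_0,h)+mh$. Replace $v,G,A,\Lambda$ by
\[
\frac{v(t_0+ht,\sqrt hx)}{hM},\qquad \frac{G(M\,\cdot)}M,\qquad hA,\qquad h\Lambda .
\]
This preserves \eqref{model} and \eqref{modelA}. We may thus assume that $t_0=0$, $h=1$, $m\le1$, and that there is a free $U$ with
\[
\hat v:=v-U,\qquad |D^2\hat v|\le1,\qquad|D^3U|\le1\quad\text{on }[0,1]\times\R^d .
\]
We must show that $\omega(v;0,\theta)\le\frac12$.

Let $\kappa\ge4$ and $n\ge1$ be chosen later. The constants $C$ below do not depend on them. Set
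\[
s_i:=\kappa^{-i},\qquad\theta:=s_{n+1},\qquad \e:=e^{-\kappa^3},\qquad V_i(\tau):=P_{s_i-\tau}\hat v(s_i)\quad(1\le i\le n).
\]
The $V_i$ are free, and by \eqref{smooth},
\begin{equation}\label{Vi}
|D^2V_i|\le1,\qquad|D^3V_i|\le2s_i^{-1/2}\qquad\text{on }[0,s_{i+1}]\times\R^d .
\end{equation}
Fix $(t,x)\in[0,\theta]\times\R^d$, let $X$ be as in \eqref{FBSDE}, and write $\xi=\xi^{t,x}$. We show in five steps that $D^2\hat v(t,x)$ is close to the average of the $D^2V_i(t,x)$.

\step1 We first select scales with small energy. Put $\hat Y^j_\tau:=D^j\hat v(\tau,X_\tau)$. By \eqref{smooth}, $|D^4U|\le2$ on $[0,\frac12]$. The generators of $X$ and $\xi$ differ by $DG:D^2$, and $|DG|\le K$. Hence, on $[t,\frac12]$,
\begin{equation}\label{hat}
\begin{aligned}
d\hat Y^1&=\big(-A\hat Y^1+O(1)\big)d\tau+\hat Y^2\sigma\,dW,\\
d\hat Y^2&=\big(R-A\hat Y^2-\hat Y^2A+O(1)\big)d\tau+\hat Z\,dW .
\end{aligned}
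\end{equation}
Lemma \ref{lem-max} gives $\E\int_t^1\tr R\,d\tau\le C$. The process $|\hat Y^2|^2$ is bounded by $1$, and its drift is
\[
|\hat Z|^2+4|(-A)^{1/2}\hat Y^2|^2+2\hat Y^2:R+O(1).
\]
It follows that
\[
\E\int_t^{1/2}\mathsf e_\tau\,d\tau\le C,\qquad\text{where}\quad \mathsf e:=1+\tr R+|\hat Z|^2+|(-A)^{1/2}\hat Y^2|^2 .
\]
Call $i\in\{1,\dots,n\}$ \emph{good} if $\E\int_{s_{i+1}}^{s_i}\mathsf e\,d\tau\le\e^4$. All but at most $C\e^{-4}$ indices are good. In Steps 2--4 we fix a good $i$ and write $s:=s_i$ and $r:=s_{i+1}=s/\kappa$. Since $\mathsf e\ge1$, we have $s\le2\e^4$.

\step2 We show that the gradient is almost affine along $X$. Let $\Pi:=\Pi_{\e^2/s}$ and $\Theta:=\Pi\hat Y^2_r\Pi$. Then
\begin{equation}\label{Theta}
|\Theta|\le1,\qquad |S_\tau\Theta-\Theta|=|\Theta S_\tau-\Theta|\le\e^2\quad\text{for }0\le\tau\le s .
\end{equation}
By \eqref{hat} and the choice of $i$, $\E|\Pi\hat Y^2_\tau\Pi-\Theta|\le C\e^2$ for $\tau\in[r,s]$. This difference is bounded by $2$, so its second moment is also at most $C\e^2$. Moreover,
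\[
|\hat Y^2-\Pi\hat Y^2\Pi|^2\le2|(I-\Pi)\hat Y^2|^2\le2s\e^{-2}\mathsf e .
\]
Thus
\begin{equation}\label{const}
\E\int_r^s|\hat Y^2_\tau-\Theta|^2d\tau\le C\e^2s .
\end{equation}
By \eqref{hat} again, $\hat Y^2_r$ differs from $\E[S_{\tau-r}\hat Y^2_\tau S_{\tau-r}|\cF_r]$ by at most $C\e^4$ in $L^1$. Averaging over $\tau\in[r,s]$ and using \eqref{Theta} and \eqref{const}, we get
\begin{equation}\label{left}
\E|\hat Y^2_r-\Theta|\le C\e .
\end{equation}
Now define
\[
\Phi(z):=S_{s-r}D\hat v(s,z)-\hat Y^1_r-\Theta\big(z-S_{s-r}X_r\big),\qquad z\in\R^d .
\]
This random function is determined by $X_r$, and $|D\Phi|\le2$. By \eqref{hat},
\[
\Phi(X_s)=\int_r^s\big(S_{\tau-r}\hat Y^2_\tau-\Theta S_{s-\tau}\big)\sigma\,dW_\tau+O(s).
\]
The operator norm of $\sigma$ is at most $C$. So \eqref{Theta}, \eqref{const} and the BDG inequality give
\begin{equation}\label{PhiX}
\|\Phi(X_s)\|_2\le C\e\sqrt s,\qquad\|\Phi(X_s)\|_4\le C\sqrt s .
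\end{equation}

\step3 We transfer this information to the Gaussian process by proving that
\begin{equation}\label{Phixi}
\|\Phi(\xi_s)\|_2\le C\sqrt{s/\kappa}.
\end{equation}
Let $\tilde X=X$ on $[t,r]$, write $\tilde\sigma_\tau:=\sigma(w(\tau,\tilde X_\tau))$, and on $[r,s]$ let
\[
d\tilde X=A\tilde X\,d\tau-r^{-1}(\tilde X-\xi)\,d\tau+\tilde\sigma\,dW .
\]
For $\tau\in[r,s]$,
\[
\tilde X_\tau-\xi_\tau=\int_t^\tau e^{-(\tau-\max(\tau',r))/r}S_{\tau-\tau'}(\tilde\sigma_{\tau'}-I)\,dW_{\tau'} .
\]
Since $|\tilde\sigma-I|\le2K$, the BDG inequality gives the first of the bounds
\begin{equation}\label{couple}
\|\tilde X_\tau-\xi_\tau\|_4\le C\sqrt r,\qquad\|\Phi(\tilde X_s)\|_4\le C\sqrt s .
\end{equation}
The second follows from the first, \eqref{close}, \eqref{PhiX} and $|D\Phi|\le2$.

We remove the added drift by Girsanov's theorem. Set $\upsilon:=r^{-1}\tilde\sigma^{-1}(\tilde X-\xi)\mathbf 1_{[r,s]}$, so that $\E\int|\upsilon|^2d\tau\le Cs/r=C\kappa$. Let $\zeta$ be the first time at which $\int_r^\cdot|\upsilon|^2d\tau$ reaches $\kappa^3/2$, with $\zeta=s$ if there is none. Then $\bP(\zeta<s)\le C\kappa^{-2}$. The process $W':=W-\int_t^{\cdot\wedge\zeta}\upsilon\,d\tau$ is a Brownian motion under an equivalent measure $\bP'$, and
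\[
\E'\big[(d\bP/d\bP')^2\big]\le e^{\kappa^3/2}.
\]
Let $X'$ be the strong solution of the equation for $X$ driven by $W'$. Then $X'=\tilde X$ up to time $\zeta$, and the law of $X'$ under $\bP'$ is the law of $X$ under $\bP$. Recall that $\Phi$ is determined by $X_r=X'_r$. By the Cauchy--Schwarz inequality and \eqref{PhiX},
\[
\bP\big(|\Phi(\tilde X_s)|>\sqrt{\e s}\big)\le C\kappa^{-2}+e^{\kappa^3/4}\,\bP\big(|\Phi(X_s)|>\sqrt{\e s}\big)^{1/2}\le C\kappa^{-2}+Ce^{-\kappa^3/4}\le C\kappa^{-2}.
\]
With the second bound in \eqref{couple}, this yields $\|\Phi(\tilde X_s)\|_2\le\sqrt{\e s}+C\sqrt{s/\kappa}$. The first bound in \eqref{couple} and $|D\Phi|\le2$ now give \eqref{Phixi}.

\step4 We return to the Hessian. For fixed $X_r$, we have $DP_{s-r}\Phi=D^2V_i(r)-\Theta S_{s-r}$. Apply \eqref{smooth} at the point $\xi_r$, conditionally on $\cF_r$:
\[
\|D^2V_i(r,\xi_r)-\Theta S_{s-r}\|_2\le(s-r)^{-1/2}\|\Phi(\xi_s)\|_2\le C\kappa^{-1/2}.
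\]
By \eqref{Vi} and \eqref{close}, replacing $\xi_r$ by $X_r$ costs at most $C\kappa^{-1/2}$. With \eqref{Theta} and \eqref{left} we obtain
\[
\E|D^2(\hat v-V_i)(r,X_r)|\le C\kappa^{-1/2}.
\]
Apply Lemma \ref{lem-max} on $[t,r]$ to the free function $U+V_i$. By \eqref{Vi},
\begin{equation}\label{good}
|D^2(\hat v-V_i)(t,x)|\le C\kappa^{-1/2}\qquad\text{for every good }i .
\end{equation}

\step5 Let $U':=U+\frac1n\sum_{i=1}^nV_i$. This function is free on $[0,\theta]$ and does not depend on the chosen point $(t,x)$. For an index that is not good, the left side of \eqref{good} is at most $2$. Hence, on $[0,\theta]\times\R^d$,
\[
|D^2(v-U')|\le C\kappa^{-1/2}+\frac C{n\e^4},\qquad\sqrt\theta\,|D^3U'|\le3\kappa^{-1/2}.
\]
Choosing first $\kappa$ and then $n$ large, we get $\omega(v;0,\theta)\le\frac12$.
\end{proof}

Define $\beta\in(0,1]$ by $\theta^{\beta/2}=\frac12$.

\begin{cor}\label{cor-model}
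There is $c_0>0$ with the following property. Let $H\le1$, $\Lambda H\le c_0$, and $\phi=\phi_0+\phi_1$ with $\phi_0,\phi_1\in C_b^\infty(\R^d)$. Then \eqref{model} has a regular solution on $[t,t+H]$ with $v(t+H)=\phi$, and for $0<h\le H$,
\[
\omega(v;t,h)\le C(h/H)^{\beta/2}\Big(\|D^2\phi_0\|+\sqrt H\,\|D^3\phi_1\|+\Lambda H\|D^2\phi\|\Big).
\]
\end{cor}

\begin{proof}
Suppose that a regular solution exists on $[t',t+H]$, with $t'\ge t$. Lemma \ref{lem-max} with $U=0$ gives $\|w\|\le C\|D^2\phi\|+C\Lambda H\|w\|$. Thus $\|w\|\le C\|D^2\phi\|$ if $c_0$ is small. Iterating Theorem \ref{thm-decay} gives
\begin{equation}\label{power}
\omega(v;t',h)\le4(h/h')^{\beta/2}\big(\omega(v;t',h')+mh'\big),\qquad 0<h\le h'\le t+H-t' .
\end{equation}
By \eqref{osc} and Duhamel's formula, $\|v(t')\|_{C^{2+\beta/2}}$ stays bounded when $t'$ is away from $t+H$. So Lemma \ref{lem-local} continues the solution down to time $t$. Finally, Lemma \ref{lem-max} with $U(\tau)=P_{t+H-\tau}\phi_1$ gives
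\[
\omega(v;t,H)\le C\big(\|D^2\phi_0\|+\sqrt H\|D^3\phi_1\|+mH\big),
\]
and \eqref{power} completes the proof.
\end{proof}

\section{Dimension-free estimates for general equations}\label{sect-general}

Constants may now depend on $K,\lambda,\delta$ and $T$. Set
\[
\alpha:=\min(\beta/2,\delta^2),\qquad\rho(t):=\min(1,T-t),\qquad\Gamma_hu(t):=D^2P_hu(t+h).
\]

\begin{thm}\label{thm-finite}
Let $G$ be smooth and let Assumption \ref{A} hold on $\R^d$. For $g\in C_b^\infty(\R^d)$, equation \eqref{HJB} has a regular solution on $[0,T]$. For $t<T$, $\rho=\rho(t)$ and $0<h\le\rho/2$,
\begin{equation}\label{apriori}
\rho\|Ju(t)\|+\rho\,(\rho/h)^{\alpha/2}\Big(\|D^2u(t)-\Gamma_hu(t)\|+\sqrt h\,\|D\Gamma_hu(t)\|\Big)\le C(1+\|g\|).
\end{equation}
In particular, \eqref{EK} holds.
\end{thm}

\begin{proof}
Estimate \eqref{EK} follows from \eqref{apriori}: take $h=|k|^2$ if $|k|^2\le\rho/2$, and use the bound on $Ju$ otherwise. By Lemma \ref{lem-local}, it therefore suffices to prove \eqref{apriori} for a regular solution on an interval $[t_0,T]$. Formula \eqref{FK} with $\psi=0$ gives $\|u\|\le C(1+\|g\|)$. We proceed in four steps.

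\step1 We introduce a seminorm built from local linear functionals of $u$. Put
\[
\cD_hu:=|\Gamma_hu-\Gamma_{h/2}u|+\sqrt h\,|D\Gamma_hu| .
\]
A free function satisfies $\Gamma_hU=D^2U$. So \eqref{smooth} shows that, for every regular $\phi$,
\begin{equation}\label{D}
\cD_h\phi(t,x)\le3\,\omega(\phi;t,h),\qquad\cD_h\phi(t,x)\le\frac Ch\max_{t'\in\{t+h/2,\,t+h\}}\|\phi(t',\xi^{t,x}_{t'})\|_2 .
\end{equation}
Define, with $t\in[t_0,T)$ and $0<h\le\rho(t)/2$,
\[
M:=\sup_t\rho(t)\big(1+\|Ju(t)\|\big),\qquad N:=\sup_{t,h}\rho(t)^{1+\alpha/2}h^{-\alpha/2}\|\cD_hu(t)\| .
\]
Duhamel's formula gives $|\Gamma_hu-D^2u|\le h\|D^2\cL_0u\|$, and $\cL_0u=-G(\cdot,Ju)$ is regular. Hence $N<\infty$. Summing over the scales $2^{-j}h$, we get for $h\le\rho/2$
\begin{equation}\label{tele}
\|D^2u(t)-\Gamma_hu(t)\|+\sqrt h\,\|D\Gamma_hu(t)\|\le CN\rho^{-1}(h/\rho)^{\alpha/2}.
\end{equation}
It remains to bound $M+N$. Take $h=\eta\rho$ in \eqref{tele}, and use $|\Gamma_hu|\le2\|u\|/h$ and $\|Du(t)\|\le2\|u\|+\|D^2u(t)\|$. This gives
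\begin{equation}\label{interp}
M\le C\eta^{\alpha/2}N+C\eta^{-1}(1+\|u\|),\qquad0<\eta\le\tfrac12 .
\end{equation}

\step2 We freeze the equation. Let $0<\vartheta\le\min(\frac14,c_0^2)$. Fix $(t,x)$, write $\rho=\rho(t)$, and let $h\le\vartheta^2\rho$. Set
\[
H:=h/\vartheta\le\vartheta\rho,\qquad\Lambda:=H^{-1/2},\qquad(y_0,p):=(u,Du)(t,x),
\]
\[
G_0(\gamma):=G^\circ(t,x,y_0,p,\Pi_\Lambda\gamma\Pi_\Lambda),\qquad \chi(\tau):=\int_\tau^{t+H}G(t,S_{\tau'-t}x,y_0,p,0)\,d\tau' .
\]
The function $G_0$ is concave and satisfies \eqref{modelA}, and $\Lambda H=\sqrt H\le c_0$. Let $v$ solve $\cL_0v+G_0(D^2v)=0$ with $v(t+H)=u(t+H)$. Apply Corollary \ref{cor-model} with $\phi_1=P_Hu(t+2H)$, and use \eqref{tele} at time $t+H$ and scale $H$. By \eqref{D},
\begin{equation}\label{Dv}
\cD_hv(t,x)\le C\vartheta^{\beta/2}(N+M)\rho^{-1}(H/\rho)^{\alpha/2}.
\end{equation}

\step3 We estimate the freezing error. The function $u-\chi$ satisfies $\cL_0(u-\chi)+G_0(D^2u)=-\mathsf r$, where
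\[
\mathsf r(\tau,z):=G(\tau,z,Ju(\tau,z))-G_0(D^2u(\tau,z))-G(t,S_{\tau-t}x,y_0,p,0).
\]
Let $M':=M/\rho$. We claim that for every $X$ admissible from $(t,x)$ and every $\tau\in[t,t+H]$,
\begin{equation}\label{res}
\|\mathsf r(\tau,X_\tau)\|_2\le CM'(H/\rho)^{\alpha/2}.
\end{equation}

We first control the change in $(u,Du)$. Let $l:=\sqrt{H\rho}\in[2H,\rho/2]$ and $V(\tau):=P_{t+l-\tau}u(t+l)$. On $[t,t+l]$ we have $|Ju|+|\cL_0u|+|JV|\le CM'$. Duhamel's formula and \eqref{smooth} give
\[
|u-V|+|Du-DV|\le CM'\sqrt l .
\]
By \eqref{close}, $(V,DV)(\tau,X_\tau)$ lies within $CM'\sqrt H$ in $L^2$ of $P_{\tau-t}[(V,DV)(\tau)](x)$. The first component of the latter is $V(t,x)$. For the second, $DV(t)=S_{\tau-t}P_{\tau-t}DV(\tau)$, and by \eqref{smooth},
\[
|(I-S_{\tau-t})DV(\tau)|\le CM'\sup_{\mu\ge0}(1-e^{-\mu H})e^{-\mu l/2}\le CM'H/l .
\]
Altogether,
\[
\|(u,Du)(\tau,X_\tau)-(y_0,p)\|_2\le CM'(H/\rho)^{1/4}.
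\]

Next, Assumption \ref{A}(i) and \eqref{close} give $\E|X_\tau-S_{\tau-t}x|_\X^2\le CH^\delta$. By Assumption \ref{A}(ii), replacing the first term of $\mathsf r(\tau,X_\tau)$ by $G(t,S_{\tau-t}x,y_0,p,D^2u(\tau,X_\tau))$ therefore costs at most $CM'(H^{\delta^2/2}+(H/\rho)^{1/4})$ in $L^2$. What remains is
\[
G^\circ(t,S_{\tau-t}x,y_0,p,D^2u)-G^\circ(t,x,y_0,p,\Pi_\Lambda D^2u\,\Pi_\Lambda),
\]
which is $O(M'H^{\delta/2})$ by Assumption \ref{A}(iv). Since $\alpha\le\min(\frac12,\delta^2)$, this proves \eqref{res}.

Now let $t'\in\{t+h/2,t+h\}$. Apply \eqref{FK} for $G_0$ to the pair $(u-\chi,v)$ on $[t',t+H]$, starting from the random point $\xi^{t,x}_{t'}$. Both functions are regular, so the diffusion in \eqref{FK} has Lipschitz coefficients. Its concatenation with $\xi^{t,x}$ on $[t,t']$ is admissible from $(t,x)$. Hence \eqref{res} gives
\[
\|(u-\chi-v)(t',\xi^{t,x}_{t'})\|_2\le CHM'(H/\rho)^{\alpha/2}.
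\]
As $\chi$ depends only on time, \eqref{D} yields
\begin{equation}\label{Duv}
\cD_h(u-v)(t,x)\le C\vartheta^{-1}M\rho^{-1}(H/\rho)^{\alpha/2}.
\end{equation}

\step4 We use \eqref{Dv} and \eqref{Duv} when $h\le\vartheta^2\rho$, and $\cD_hu\le C\|u\|/h$ otherwise. This gives
\[
N\le C\vartheta^{(\beta-\alpha)/2}N+C\vartheta^{-3}(M+\|u\|).
\]
Choose $\vartheta$ so that the first term can be absorbed, and then choose $\eta$ small in \eqref{interp}. We conclude that $M+N\le C(1+\|u\|)$.
\end{proof}

\section{Global well-posedness in infinite dimensions}\label{sect-infinite}

We return to the space $\X$ and prove the main result.

\begin{thm}\label{thm-main}
Let Assumption \ref{A} hold, and let $g$ be bounded and uniformly continuous on $\X$. Then \eqref{HJB} has a unique classical solution $u$. It satisfies \eqref{EK} for all $t<T$, $x\in\X$ and $k\in\ell^2\setminus\{0\}$. The exponent $\alpha>0$ depends only on $K,\lambda,\delta$, and the constant $C$ only on these and $T$.
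\end{thm}

\begin{proof}
We proceed in four steps.

\step1 We construct approximations. Restrict $G$ and $g$ to states and jets supported in the first $d$ coordinates, extend $G$ by constants in time, and mollify in all variables. If the mollification radius is small enough, the resulting $G_d$ and $g_d$ satisfy
\[
|G_d-G|\le(1+|y|)/d,\qquad|g_d-g|\le1/d
\]
on their domains. Moreover, $G_d$ is smooth and satisfies Assumption \ref{A} with $K$ multiplied by an absolute constant. This is clear for (ii) and (iii). For the first part of (iv), note that $|S_hz-z|_\X\le h$ for all sufficiently small shifts $z\in\R^d$. For the second part, note that $\gamma-\eta$ and $\Pi_{1/h}\gamma\Pi_{1/h}-\eta$ have the same compression by $\Pi_{1/h}$. We enlarge $K$ accordingly. Let $u_d$ be given by Theorem \ref{thm-finite}. We regard $u_d$ and $g_d$ as functions on $\X$ through $\pi_d$.

An admissible process from $(t,x)$, in any dimension, satisfies for $s\le T$ and $d\ge0$
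\begin{equation}\label{tail}
\E|X_s-\pi_dX_s|_\X^2\le2|x-\pi_dx|_\X^2+C\sum_{i>d}q_i\int_0^Te^{-2\mu_i\tau}d\tau .
\end{equation}
Indeed, $\sum_{i>d}q_ie^{-2\mu_i\tau}$ is the squared Hilbert--Schmidt norm of $(I-\pi_d)S_\tau:\ell^2\to\X$. The right side of \eqref{tail} tends to $0$ as $d\to\infty$, uniformly for $x$ in a compact set $\cK\subset\X$. In particular, the laws of all such $X_s$, started in $\bigcup_{d}\pi_d\cK$, form a tight family.

The $g_d$ have a common bound and a common modulus of continuity. By \eqref{FK} with $\psi=0$ and by \eqref{close}, there is a modulus $\varpi$, independent of $d$, such that
\begin{equation}\label{terminal}
\|u_d(s)-P_{T-s}g_d\|\le\varpi(T-s).
\end{equation}

\step2 We prove convergence. Fix $s<T$ and $d<d'$. By \eqref{apriori}, on $[0,s]$ the function $u_d$ solves the equation of $u_{d'}$ up to an error of at most $C_s(d^{-1}+|z-\pi_dz|_\X^\delta)$ at the point $z$. So \eqref{FK} and \eqref{terminal} give, for $t\le s$,
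\[
|u_d-u_{d'}|(t,x)\le C\varpi(T-s)+C_s\sup_X\E\Big[|g_d-g_{d'}|(X_T)+\frac1d+\int_t^s|X_\tau-\pi_dX_\tau|_\X^\delta\,d\tau\Big].
\]
The supremum is over admissible processes in $\R^{d'}$ from $(t,\pi_{d'}x)$. For $t>s$ the same bound without the integral follows directly from \eqref{terminal}. Let $d\to\infty$, using \eqref{tail}, and then let $s\to T$. We see that $u_d$ converges uniformly on compact subsets of $[0,T]\times\X$. The limit $u$ is bounded and continuous, and $u(T)=g$.

\step3 We pass to the limit in the derivatives. Fix $s<T$ and a small $h>0$. By \eqref{smooth}, Step 2 and tightness, the sequences $DP_hu_d(t+h)$ and $\Gamma_hu_d(t)$ are uniformly Cauchy on compact subsets of $[0,s]\times\X$. By Duhamel's formula and \eqref{apriori}, they differ from $Du_d(t)$ and $D^2u_d(t)$ by at most $C_sh^{\alpha/2}$. Hence $Ju_d$ converges in $\R\times\ell^2\times\bS$, uniformly on compact subsets of $[0,T)\times\X$. Taylor's formula along segments with direction in $\ell^2$ identifies the limit with $Ju$. Both \eqref{duhamel} and \eqref{EK} pass to the limit.

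\step4 It remains to prove uniqueness. Let $\tilde u$ be a classical solution, and fix $t<s<T$ and $x\in\X$. Define
\[
\phi_d(\tau,z):=\E\,\tilde u(\tau,z+\xi^\perp_\tau),\qquad\xi^\perp:=(I-\pi_d)\xi^{t,x},\qquad(\tau,z)\in[t,s]\times\R^d .
\]
The coordinates of $\xi$ are independent Markov processes. So \eqref{duhamel} gives Duhamel's formula for $\phi_d$ in $\R^d$, with the bounded continuous source $\E[G(\cdot,J\tilde u)(\tau,z+\xi_\tau^\perp)]$. The jet $J\phi_d$ is the restriction of $\E J\tilde u(\tau,z+\xi_\tau^\perp)$ to the first $d$ coordinates, and it is bounded and continuous. Therefore $\phi_d\in C^{1,2}$.

We have $\sup_\tau\E|\xi^\perp_\tau|_\X^2\to0$, and $J\tilde u$ is continuous. Thus the error of $\phi_d$ in the equation of $u_d$ is bounded independently of $d$, and tends to $0$ uniformly on $[t,s]\times(\cK\cap\R^d)$ for each compact $\cK$. Also $\phi_d(t,\pi_dx)=\tilde u(t,x)$. Apply \eqref{FK} to $(\phi_d,u_d)$ and let $d\to\infty$. By \eqref{terminal} and tightness,
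\[
|\tilde u-u|(t,x)\le C\varpi(T-s)+C\sup_X\E\big|\tilde u(s,X_s)-P_{T-s}g(X_s)\big|,
\]
where $X$ ranges over admissible processes from the points $(t,\pi_dx)$, $d\ge1$. As $s\to T$, the bounded function $\tilde u(s)-P_{T-s}g$ tends to $0$ uniformly on compact sets. By tightness, $\tilde u=u$.
\end{proof}

\section{Bootstrap to higher derivatives}\label{sect-boot}

As in \cite[Section 4]{MZZ}, we now adjoin further derivatives to the system, one order at a time.

\begin{assum}\label{B}
The map $(k,y)\mapsto G(t,x+k,y)$, $k\in\ell^2$, is $C^\infty$. For $i+l\ge1$ and $L>0$, the derivative $\pa_k^i\pa_y^lG$ is bounded as an $l$-linear map with values in the Hilbert--Schmidt tensors of order $i$, uniformly in $t$, $x$ and $|y|\le L$.
\end{assum}

\begin{thm}\label{thm-smooth}
Under the conditions of Theorem \ref{thm-main} and Assumption \ref{B}, all derivatives $D^ju$ exist for $t<T$. For each $j$ and each $s<T$, $|D^ju|$ is bounded on $[0,s]\times\X$.
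\end{thm}

\begin{proof}
It suffices to bound $D^ju_d$ independently of $d$. Indeed, all partial derivatives of $u_d$ then converge pointwise by the Arzel\`a--Ascoli theorem. So the tensors $D^ju_d$ converge weakly, and the bounds on them and on their Taylor remainders pass to the limit.

The $G_d$ satisfy Assumption \ref{B} uniformly. We drop the index $d$ and work on time intervals away from $T$, on which the constants may depend. Let $Y^j:=D^ju$ and
\[
\cL:=\cL_0+\pa_pG\cdot D+\pa_\gamma G:D^2,
\]
with the derivatives of $G$ evaluated along $Ju$. Differentiating the equation $j$ times gives
\[
\cL Y^j+A^{(j)}Y^j+F_j=0 .
\]
Here $A^{(j)}\le0$ is the sum of the actions of $A$ on the $j$ indices. By the chain rule, $F_j$ is the sum of $\pa_{y_0}G\,Y^j$ and of terms
\[
\pa_k^i\pa_y^lG\,[D^{j_1}Ju,\dots,D^{j_l}Ju],\qquad i+j_1+\dots+j_l=j,\quad1\le j_1,\dots,j_l<j .
\]
Summing squares over the indices shows that such a term has norm at most $C\prod_r|D^{j_r}Ju|$. Moreover,
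\begin{equation}\label{bochner}
\cL|Y^j|^2\ge\lambda|Y^{j+1}|^2-2|Y^j||F_j| .
\end{equation}

We use the following observation. Suppose that $\Psi\ge0$ is regular and $\cL\Psi\ge c\Psi^2-C$ on $[t,t+h]$. Along the diffusion generated by $\cL$, the function $\varphi(\tau)=\E\Psi(\tau,X_\tau)$ is bounded and satisfies $\varphi'\ge c\varphi^2-C$. Since it does not blow up,
\begin{equation}\label{riccati}
\Psi(t,\cdot)\le\sqrt{2C/c}+2/(ch).
\end{equation}

\step1 We bound $Y^3$. Let $\psi:=1+|Y^3|^2$. Since $Ju$ is bounded,
\[
|F_2|\le C\psi,\qquad|F_3|\le C\psi^{1/2}(\psi+|Y^4|),\qquad\text{and so}\quad\cL\psi\ge\tfrac\lambda2|Y^4|^2-C\psi^2 .
\]
Let $\eta\in(0,1)$ be small, and put $U(\tau):=P_{t+2h-\tau}u(t+2h)$ and $\hat w:=D^2(u-U)$. By \eqref{apriori} we can choose $h$, independently of $d$ and $t$, so that $|\hat w|\le\eta$ on $[t,t+h]$. On this interval $|D^3U|+|D^4U|\le C_h$. As in \eqref{bochner},
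\[
\cL|\hat w|^2\ge\lambda|D\hat w|^2-C\eta\psi-C_h\ge\tfrac\lambda4\psi-C_h .
\]
For $\Psi:=(\eta+|\hat w|^2)\psi$ we get
\[
\cL\Psi\ge\tfrac\lambda4\psi^2-C_h\psi+\tfrac{\lambda\eta}2|Y^4|^2-C\eta\psi^2-C\eta|D\hat w||Y^3||Y^4|\ge\tfrac\lambda8\psi^2-C_h .
\]
The last step uses Young's inequality and the smallness of $\eta$. Since $\eta\psi\le\Psi\le2\psi$, \eqref{riccati} bounds $Y^3(t)$.

\step2 Let $j\ge4$, assume that $Y^0,\dots,Y^{j-1}$ are bounded away from $T$, and let $\psi:=1+|Y^j|^2$. Then $|F_{j-1}|\le C\psi^{1/2}$ and $|F_j|\le C(\psi+|Y^{j+1}|)$. By \eqref{bochner},
\[
\cL|Y^{j-1}|^2\ge\tfrac\lambda2\psi-C,\qquad\cL\psi\ge\tfrac\lambda2|Y^{j+1}|^2-C\psi^{3/2}.
\]
For $\Psi:=(L+|Y^{j-1}|^2)\psi$ with $L$ large,
\[
\cL\Psi\ge\tfrac\lambda2\psi^2+\tfrac{\lambda L}2|Y^{j+1}|^2-C\psi|Y^{j+1}|-C_L\psi^{3/2}\ge\tfrac\lambda4\psi^2-C_L .
\]
Now \eqref{riccati} bounds $Y^j$, which completes the induction.
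\end{proof}

\section{Stochastic evolution equations with volatility control}\label{sect-control}

Let $\mathbb A$ be a separable metric space. Controls are $\mathbb A$-valued processes $\nu$, progressively measurable for the filtration of $W$. Consider the equation, in the mild sense,
\begin{equation}\label{state}
dX_s=\big(AX_s+b(X_s,\nu_s)\big)ds+\sigma(X_s,\nu_s)\,dW_s,\qquad X_t=x,
\end{equation}
and the value function
\[
V(t,x):=\inf_\nu\E\Big[g(X_T)+\int_t^Tf(X_s,\nu_s)\,ds\Big].
\]
The Hamiltonian is
\[
G(x,y):=\inf_{\nu\in\mathbb A}\mathsf h(x,y,\nu),\qquad\mathsf h(x,y,\nu):=\tfrac12\big(\sigma^2(x,\nu)-I\big):\gamma+b(x,\nu)\cdot p+f(x,\nu).
\]

\begin{assum}\label{Cc}
(i) The map $(b,\sigma-I,f):\X\times\mathbb A\to\ell^2\times\bS\times\R$ is bounded, continuous, and Lipschitz in $x$ uniformly in $\nu$. Moreover, $\sigma\ge\sqrt\lambda I$.

\noindent(ii) $g$ is bounded and uniformly continuous, and Assumption \ref{A}(i) and (iv) hold.
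\end{assum}

Parts (ii) and (iii) of Assumption \ref{A} then hold for a suitable $K$. The process $X-\xi^{t,x}$ solves an equation in $\ell^2$ with bounded Lipschitz coefficients, so \eqref{state} is well-posed.

\begin{thm}\label{thm-control}
Let Assumption \ref{Cc} hold.

\noindent(i) $V$ is the unique classical solution of \eqref{HJB}, and it satisfies \eqref{EK}.

\noindent(ii) Assume also that Assumption \ref{B} holds and that $\mathsf h$ has a Borel minimizer $\nu^*(x,y)$. Then \eqref{state} with the feedback $\nu_s=\nu^*(X_s,JV(s,X_s))$ has a pathwise unique solution adapted to $W$, and this control is optimal.
\end{thm}

\begin{proof}
(i) Let $u$ be given by Theorem \ref{thm-main}, and put
\[
\psi(\tau,z,\nu):=\mathsf h(z,Ju(\tau,z),\nu)-G(z,Ju(\tau,z))\ge0 .
\]
Apply It\^o's formula to $u_d(\tau,\pi_dX_\tau)$ and let $d\to\infty$. For every control and every $s<T$,
\begin{equation}\label{verif}
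\E\Big[u(s,X_s)+\int_t^sf(X_\tau,\nu_\tau)d\tau\Big]=u(t,x)+\E\int_t^s\psi(\tau,X_\tau,\nu_\tau)d\tau .
\end{equation}
The controlled processes have the form \eqref{adm}, so they satisfy \eqref{tail} and the first bound in \eqref{close}. By the latter and \eqref{terminal}, the left side of \eqref{verif} converges to the cost of $\nu$ as $s\to T$, uniformly in $\nu$. Thus $u\le V$.

Conversely, divide $[t,s]$ into $n$ equal intervals. On the interval starting at $t_i$, use a constant control with $\psi(t_i,X_{t_i},\nu)\le1/n$, chosen measurably from a countable dense set. The laws of the $X_{t_i}$ are tight, so $X_\tau-X_{t_i}\to0$ in probability, uniformly over the intervals. The functions $\psi(\cdot,\cdot,\nu)$ are uniformly bounded and equicontinuous on $[t,s]\times\X$. Hence the last term of \eqref{verif} tends to $0$ as $n\to\infty$. Letting $s\to T$ gives $V\le u$.

(ii) Since $G$ is differentiable in $y$, the coefficients at the minimizer are $b=\pa_pG$ and $\sigma=(I+2\pa_\gamma G)^{1/2}$. The square root is Lipschitz for the Hilbert--Schmidt norm on operators bounded below by $\lambda I$. By Theorem \ref{thm-smooth}, the closed-loop coefficients are therefore Lipschitz along $\ell^2$, uniformly on $[t,s]\times\X$ for each $s<T$. Picard iteration for $X-\xi^{t,x}$ in $\ell^2$ gives a unique solution on $[t,T)$. It extends to $T$ because the coefficients are bounded. For this control $\psi=0$, so it is optimal by \eqref{verif}.
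\end{proof}

\begin{rem}
{\rm Take $q_i=1$ and $\mu_i=\pi^2i^2$. Then $\X=L^2(0,1)$, $A$ is the Dirichlet Laplacian, and $dW$ is space-time white noise. Theorem \ref{thm-control}(i) applies to
\[
dX_s=\big(AX_s+\varphi(X_s)+b(\nu_s)\big)ds+\sigma(\nu_s)\,dW_s
\]
with running cost $f_1(X_s)+f_2(\nu_s)$. Here $\varphi:\R\to\R$ is bounded and Lipschitz, the other data are as in Assumption \ref{Cc}(i), $g$ is bounded and uniformly continuous, and
\[
\sup_\nu\big|(-A)^\delta(\sigma^2(\nu)-I)\big|<\infty\qquad\text{for some }\delta\in(0,\tfrac12].
\]
Indeed, the sum in Assumption \ref{A}(i) is $O(\sqrt h)$, the function $G^\circ$ does not depend on $x$, and $|(I-\Pi_{1/h})(\sigma^2-I)|\le Ch^\delta$.}
\end{rem}

\section{Sharpness of the Hilbert--Schmidt condition}\label{sect-sharp}

Without the Hilbert--Schmidt bound, the controller can steer the squared radius of a large block of coordinates with almost no noise. It can then be forced to commit to a decision at time zero, which creates a corner in the value function.

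\begin{thm}\label{thm-sharp}
Let $A=0$, $\sum_iq_i<\infty$, $T=1$, $b=0$ and $f=0$. There are diagonal operators $\sigma(\nu)$ with
\[
\tfrac12I\le\sigma^2(\nu)\le\tfrac32I,\qquad\sup_\nu\sum_i|\sigma^2_{ii}(\nu)-1|^p<\infty\quad\text{for every }p>2,
\]
and a bounded uniformly continuous $g$, with the following property. The function $z\mapsto V(0,(z,0,0,\dots))$ is not twice differentiable at $0$, and it is not $C^{1,\alpha}$ near $0$ for any $\alpha>0$.
\end{thm}

\begin{proof}
For $k\ge1$ let $z_k:=2^{-k^2}$, $\eta_k:=(z_k/52)^2$ and $\e_k:=\eta_k^{-2}d_k^{-1/2}$. Choose the integer $d_k$ so large that $\e_k\le\frac12$ and $d_k\e_k^{2+1/k}\le2^{-k}$. Partition $\{2,3,\dots\}$ into blocks $I_k$ of size $d_k$. For $\nu\in\mathbb A:=[-1,1]^{\mathbb N}$, set $\sigma_{11}=1$ and $\sigma^2_{ii}=1+\e_k\nu^k$ for $i\in I_k$. The stated bounds on $\sigma$ hold.

Let $\chi_k$ be the odd function that vanishes on $[0,1-\eta_k]$, equals $1$ on $[1,\infty)$, and is affine in between. Define
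\[
\varrho_k(x):=\frac{\sum_{i\in I_k}x_i^2-d_k}{\e_kd_k},\qquad g_k:=\chi_k(\varrho_k)\sin x_1-|\chi_k(\varrho_k)|,\qquad g:=\sum_k2^{-k}g_k .
\]
Each $g_k$ is Lipschitz on $\X$ and bounded by $2$. So $g$ is bounded and uniformly continuous.

Start from $(z,0,0,\dots)$ at time $0$, and write $V(z)$ for the value. By It\^o's formula,
\[
\Big\|\varrho_k(X_1)-\int_0^1\nu^k_s\,ds\Big\|_2\le\frac3{\e_k\sqrt{d_k}}=3\eta_k^2 .
\]
Replacing $\varrho_k(X_1)$ by $\int_0^1\nu^kds$ therefore changes $\E g_k(X_1)$ by at most $6\eta_k$.

Take any control $\nu$ and $z=0$. Let $\varsigma\in\{-1,1\}$ be the sign of $\int_0^{\eta_k}\nu^kds$, with $\varsigma=1$ if this integral vanishes. If $\chi_k(\int_0^1\nu^kds)\ne0$, then its sign is $\varsigma$. Since $\varsigma$ is $\cF_{\eta_k}$-measurable,
\[
\E g_k(X_1)\ge\E[\varsigma\sin W^1_1]-1-6\eta_k\ge-1-\sqrt{\eta_k}-6\eta_k .
\]
From the initial points $\pm z_k$, use the same control process, except that $\nu^k$ is replaced by $\mp1$. Then
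\[
\E g_k(X_1)\le-1-e^{-1/2}\sin z_k+6\eta_k\le-1-z_k/2+6\eta_k .
\]
The other blocks contribute at most $z_k^2$ to the second difference of the three costs. Taking the infimum over $\nu$,
\[
V(z_k)+V(-z_k)-2V(0)\le z_k^2-2^{-k}\big(z_k-26\sqrt{\eta_k}\big)=z_k^2-2^{-k-1}z_k .
\]
After division by $z_k^{1+\alpha}$, the right side tends to $-\infty$ for every $\alpha\in(0,1]$.
\end{proof}

\section{Proof of Lemma \ref{lem-local}}\label{sect-app}

Here $d$ is fixed, and constants may depend on it. On $[t_1-\tau,t_1]$ with $\tau\le1$, write
\[
[w]:=\sup_t\big(\|w(t)\|_{C^{2+\alpha}}+\|\pa_tw(t)\|_{C^\alpha}\big).
\]
We use the following linear Schauder theorem; see Krylov-Priola \cite{KP}. Let $\mathcal A_t$ be a uniformly elliptic second-order operator. Suppose that its coefficients and a function $f$ are continuous in $(t,x)$ and bounded in $C^\alpha(\R^d)$ uniformly in $t$. Then $\pa_tw+\mathcal A_tw=f$, with given $w(t_1)\in C^{2+\alpha}$, has a unique solution with $[w]<\infty$, and
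\[
[w]\le C\big(\|w(t_1)\|_{C^{2+\alpha}}+\sup_t\|f(t)\|_{C^\alpha}\big).
\]

The substitution $u(t,x)=\tilde u(t,S_{t_1-t}x)$ removes the linear drift. It gives an equation $\pa_t\tilde u+F(t,x,J\tilde u)=0$, where $F$ is $C^\infty$ and uniformly elliptic. The function $F$ and its derivatives in $(x,y)$ are bounded for bounded $y$, uniformly in $t_1$. Write $\tilde u=\phi+w$ and
\[
\mathcal A_tw:=\pa_yF(t,\cdot,J\phi)\cdot Jw,\qquad\mathcal R(w):=F(t,\cdot,J\phi+Jw)-\mathcal A_tw .
\]
We must solve $\pa_tw+\mathcal A_tw=-\mathcal R(w)$ with $w(t_1)=0$.

If $w(t_1)=0$, then $\|w(t)\|_{C^\alpha}\le\tau[w]$, and interpolation gives $\|Jw\|\le C\tau^{\alpha/2}[w]$. Let $w_1,w_2$ vanish at $t_1$, with $[w_1],[w_2]\le L$. The difference $\mathcal R(w_1)-\mathcal R(w_2)$ is the product of $J(w_1-w_2)$ with a coefficient whose supremum is at most $C_L\tau^{\alpha/2}$ and whose $C^\alpha$ norm is at most $C_L$. Hence
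\[
\sup_t\|\mathcal R(w_1)-\mathcal R(w_2)\|_{C^\alpha}\le C_L\tau^{\alpha/2}[w_1-w_2],\qquad\sup_t\|\mathcal R(0)\|_{C^\alpha}\le C .
\]
For $L$ large and then $\tau$ small, the contraction principle gives a solution. These choices depend on $\phi$ only through $\|\phi\|_{C^{2+\alpha}}$.

Spatial difference quotients of $\tilde u$ solve linear equations covered by the theorem above. Applying it repeatedly bounds all spatial derivatives on the same interval. Smoothness in time then follows from the equation. \qed

\end{document}
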